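\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}
\usepackage[left=3.5cm,right=3.5cm]{geometry}

\numberwithin{equation}{section}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}
\newcommand{\omg}{\omega_1}
\newcommand{\narrow}{\nrightarrow}
\newcommand{\unb}{\exists^{\infty}}
\newcommand{\conc}{{}^\frown}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{obs}[prop]{Observation}
\newtheorem{prob}[prop]{Problem}
\newtheorem{tclaim}{Claim}[prop]
\newtheorem*{introA}{Theorem \ref{main}}
\newtheorem*{introB}{Theorem \ref{powers}}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}

\title[Balanced independent sets and $\omega_1^2$]{Balanced independent sets and the Erd\H os--Hajnal problem on $\omega_1^2$}
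\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study independent sets in triangle-free graphs whose vertices are split into uncountably many classes of equal size. For every successor cardinal $\kappa$, we construct in ZFC a triangle-free graph and a partition of its vertices into $\kappa$ classes of size $\kappa$ so that no independent set meets $\kappa$ of the classes in a set of size $\kappa$. In arrow notation, $\kappa^2\narrow(\kappa^2,3)^2$. In particular, $\omega_1^2\narrow(\omega_1^2,3)^2$ is a theorem of ZFC. Hajnal derived this relation from the Continuum Hypothesis in 1971, and our result settles the problem of whether an additional hypothesis is needed. More generally, we prove $\kappa^{2k}\narrow(\kappa^{k+1},3)^2$ for all successor cardinals $\kappa$ and all $1\leq k<\omega$.
\end{abstract}
\maketitle

\section{Introduction}

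Suppose that an infinite graph has no large cliques and that its vertices are divided into classes of equal size. How many classes can a single independent set meet in a set of full size? C. Laflamme, A. Aranda Lopez, D. T. Soukup and R. Woodrow \cite{LASW} proved that any finite number $m$ can be achieved in a $K_n$-free graph, once the number of classes reaches a finite bound depending only on $n$ and $m$. In this paper we go to the other end of the scale: there are as many classes as vertices, and we want the independent set to be large in as many classes as there are.

This is a classical question in a different language. For ordinals $\sigma$ and $\tau$, the relation $\sigma\to(\tau,n)^2$ says that every $K_n$-free graph on $\sigma$ has an independent set of order type $\tau$. If $\kappa$ is regular and we view the ordinal $\kappa^2$ as $\kappa$ consecutive classes of size $\kappa$, then a set has order type $\kappa^2$ exactly when it meets $\kappa$ classes in a set of size $\kappa$. So we are asking whether
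\begin{equation}\label{question}
\kappa^2\to(\kappa^2,3)^2.
\end{equation}
E. Specker \cite{specker} proved \eqref{question} for $\kappa=\omega$, and his argument extends to weakly compact cardinals. The case $\kappa=\omg$ goes back to the problem list of P. Erd\H os and A. Hajnal \cite{EHproblems}. Hajnal \cite{hajnal} refuted \eqref{question} for $\omg$ using the Continuum Hypothesis, and for all successors of regular cardinals using GCH. J. Baumgartner \cite{baum75} treated successors of singular cardinals under GCH, and also obtained a counterexample from a $\kappa$-Suslin tree. For $\omg$, the assumption was weakened to the stick principle by J. Takahashi \cite{takahashi} and to $\mathfrak d=\aleph_1$ by J. Larson \cite{larson}; see \cite{LHW,CGW} for further results with cardinal characteristics and \cite{HL} for background.

Each of these hypotheses on $\omg$ fails under $\mathrm{MA}_{\aleph_1}$. Moreover, the neighbouring relation $\omg\cdot\omega\to(\omg\cdot\omega,3)^2$ is independent: it fails under CH \cite{EH} and holds under $\mathrm{MA}_{\aleph_1}$ \cite{baum89}. To the best of our knowledge, it has remained open whether \eqref{question} can hold for $\omg$, or indeed for any successor cardinal; see \cite{CGW} and \cite[Problem 1169]{bloom}. Our main result, proved in Sections \ref{graphsec} and \ref{edgesec}, shows that it cannot.

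\begin{introA}
Let $\kappa$ be a successor cardinal. There is a triangle-free graph $G_\kappa$ with a partition of its vertices into $\kappa$ classes of size $\kappa$ so that any set which meets $\kappa$ classes in a set of size $\kappa$ contains an induced copy of the half graph $H_{\kappa,\kappa}$. In particular, $$\kappa^2\narrow(\kappa^2,3)^2.$$
\end{introA}

For $\kappa=\omg$ the order type cannot be lowered, since Erd\H os and Hajnal \cite{EH} showed that $\omg^2\to(\tau,3)^2$ for every $\tau<\omg^2$.

Our starting point is Specker's triangle-free graph \cite{specker}, in which two triples of ordinals $(\alpha,\eta,\beta)$ and $(\alpha',\eta',\beta')$ are joined if $\alpha<\eta<\alpha'<\beta<\eta'<\beta'$. A pair $(\alpha,\beta)$ has no middle coordinate, and it does not help to assign one: the classes can be thinned so that the new coordinate is either constant on each class or moves together with $\beta$. We therefore use many middle coordinates at once. Each $\beta<\kappa$ is embedded into one fixed linear order of size less than $\kappa$, and every interval from a laminar family of intervals of this order marks off a part of $\beta$. No thinning can disable all of these intervals, and laminarity allows us to exclude the triangles whose edges come from different intervals. The embeddings are essentially S. Todorcevic's codes $\rho_0$ for walks on ordinals \cite{walks}, but we only need that they are increasing.

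\medskip

In Section \ref{moresec}, we extend the construction to higher powers. Erd\H os and Hajnal \cite{EH} studied relations of the following kind under GCH.

\begin{introB}
If $\kappa$ is a successor cardinal and $1\leq k<\omega$, then $\kappa^{2k}\narrow(\kappa^{k+1},3)^2$.
\end{introB}

In the same section, we show that $\mu^2\narrow(\mu^2,3)^2$ whenever the cofinality of the cardinal $\mu$ is a successor cardinal, and we give a version of Theorem \ref{main} with $\kappa$ colours. Apart from this last application, the paper is self-contained. Some remaining questions are collected in Section \ref{probsec}.

\subsection{Notations}
Throughout, $\lambda$ is an arbitrary infinite cardinal and $\kappa=\lambda^+$. Products and powers of ordinals are meant in the ordinal sense. We identify $[\kappa]^n$ with the set of increasing $n$-tuples from $\kappa$. Sets of tuples are ordered lexicographically, so $[\kappa]^n$ has order type $\kappa^n$. Concatenation of sequences is denoted by $u\conc w$, and we do not distinguish $\gamma$ from the sequence $\langle\gamma\rangle$.

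We write $\unb\gamma\,\varphi(\gamma)$ if $\varphi(\gamma)$ holds for unboundedly many $\gamma<\kappa$. If $P$ is a subset of a linear order, then $t<P$ means that $t<p$ for all $p\in P$; similarly for $P<t$.

The half graph $H_{\kappa,\kappa}$ has vertices $x_i,y_i$ for $i<\kappa$, and its edges are the pairs $x_iy_j$ with $i\leq j$. Its two sides form a rich pair in the sense of \cite{LASW}.

\section{Constructing a triangle-free graph}\label{graphsec}

Let $L$ be the set of finite sequences of ordinals less than $\lambda$; note that $|L|=\lambda$. We put $s<t$ if either $s$ is a proper initial segment of $t$, or $s(j)<t(j)$ at the first position $j$ where the two sequences differ. This is a linear order. A \emph{cell} is a set of the form
$$[s]=\{t\in L: s\text{ is an initial segment of }t\}$$
for some $s\in L$. The following is immediate from the definitions.

\begin{obs}\label{cells}
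Every cell is a convex subset of $L$. Given two cells, either one contains the other or one lies entirely below the other.
\end{obs}

\begin{lemma}\label{embed}
For every $\beta<\kappa$ there is a strictly increasing map $v_\beta:\beta\to L$.
\end{lemma}
\begin{proof}
We use induction on $\beta$, the case $\beta\leq1$ being trivial. If $\beta\geq 2$, we can split $\beta$ into consecutive intervals $I_i$ ($i<\theta$), where $\theta\leq\lambda$ and each $I_i$ has order type less than $\beta$. Indeed, for a successor we split off the last point, and for a limit we use a continuous cofinal sequence of length $\cf(\beta)\leq\lambda$. Take strictly increasing maps $w_i:I_i\to L$ and let $v_\beta(\xi)=i\conc w_i(\xi)$ for $\xi\in I_i$.
\end{proof}

We fix such maps $v_\beta$ for the rest of the paper. All of our edges will be defined through the next relation.

\begin{dfn}\label{cross}
Let $a<\beta<\kappa$ and $b<\beta'<\kappa$. We say that $(\beta,\beta')$ \emph{crosses at} $(a,b)$ if there is a cell $P$ such that
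\begin{enumerate}[(C1)]
\item $v_\beta(a)\in P$ and $v_{\beta'}(b)\in P$,
\item $v_\beta(a)\leq v_{\beta'}(b)$, and
\item the sets $v_\beta^{-1}(P)$ and $v_{\beta'}^{-1}(P)$ are disjoint.
\end{enumerate}
\end{dfn}

\begin{lemma}\label{nothree}
Let $a<a'<b<b'$. There are no $\beta_1,\beta_2,\beta_3$ such that $(\beta_1,\beta_2)$ crosses at $(a,b)$, $(\beta_1,\beta_3)$ crosses at $(a',b)$, and $(\beta_2,\beta_3)$ crosses at $(a',b')$.
\end{lemma}
\begin{proof}
Suppose otherwise, and write $f_i=v_{\beta_i}$. Let the cell $P$ witness the crossing of $(\beta_1,\beta_2)$ and let $Q$ witness that of $(\beta_2,\beta_3)$. By (C1),
$$f_1(a),\,f_2(b)\in P\qquad\text{and}\qquad f_2(a'),\,f_3(b')\in Q.$$
Monotonicity, together with (C2) for $(\beta_1,\beta_3)$, gives
\begin{equation}\label{chain}
f_1(a)<f_1(a')\leq f_3(b)<f_3(b').
\end{equation}
So a point of $P$ lies below a point of $Q$. As $f_2(a')<f_2(b)$, a point of $Q$ also lies below a point of $P$. By Observation \ref{cells}, one of the two cells contains the other.

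If $Q\subseteq P$, then both ends of \eqref{chain} are in $P$, so $f_1(a')\in P$ by convexity. We also have $f_2(a')\in Q\subseteq P$. Thus $a'\in f_1^{-1}(P)\cap f_2^{-1}(P)$, contradicting (C3) for $(\beta_1,\beta_2)$.

If $P\subseteq Q$, then both ends of \eqref{chain} are in $Q$, so $f_3(b)\in Q$. We also have $f_2(b)\in P\subseteq Q$. Thus $b\in f_2^{-1}(Q)\cap f_3^{-1}(Q)$, contradicting (C3) for $(\beta_2,\beta_3)$.
\end{proof}

\begin{dfn}\label{graph}
The graph $G_\kappa$ has vertex set $[\kappa]^2$, and its edges are the pairs $\{(\alpha,\beta),(\alpha',\beta')\}$ such that
$$\alpha<\alpha'<\beta<\beta'\quad\text{and}\quad(\beta,\beta')\text{ crosses at }(\alpha',\beta).$$
Its \emph{classes} are the sets $V_\alpha=\{(\alpha,\beta):\alpha<\beta<\kappa\}$ for $\alpha<\kappa$.
\end{dfn}

\begin{prop}\label{trianglefree}
$G_\kappa$ is triangle-free.
\end{prop}
\begin{proof}
The vertices of a triangle could be listed as $(\alpha_i,\beta_i)$ for $i=1,2,3$ with
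$$\alpha_1<\alpha_2<\alpha_3<\beta_1<\beta_2<\beta_3.$$
Its three edges then contradict Lemma \ref{nothree} with $(a,a',b,b')=(\alpha_2,\alpha_3,\beta_1,\beta_2)$.
\end{proof}

\section{Finding edges in balanced sets}\label{edgesec}

We now show that an arbitrary unbounded subset of a class has a cell whose preimages can be moved around freely. To say this precisely, we use the following terminology.

\begin{dfn}
Let $A\subseteq[\kappa]^n$. A tuple $u$ of length $j\leq n$ is \emph{good for} $A$ if
$$\unb\gamma_{j+1}\dots\unb\gamma_n\ \ u\conc(\gamma_{j+1},\dots,\gamma_n)\in A.$$
We call $A$ \emph{full} if the empty tuple is good for $A$.
\end{dfn}

So the good tuples of length $n$ are the elements of $A$, and a shorter tuple $u$ is good exactly when the set
$$N(A,u)=\{\gamma<\kappa:u\conc\gamma\text{ is good for }A\}$$
is unbounded. Hence, if $A$ is full, we can build an element of $A$ one coordinate at a time, each time exceeding any bound we wish. The next lemma is a standard closure argument.

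\begin{lemma}\label{club}
Let $\mathcal A$ be a family of fewer than $\kappa$ subsets of $[\kappa]^n$. There is an unbounded set $E\subseteq\kappa$ with the following property. If $(\gamma_1,\dots,\gamma_n)\in A\in\mathcal A$, and for each $j\leq n$ there is $\delta\in E$ with $\gamma_1,\dots,\gamma_{j-1}<\delta\leq\gamma_j$, then $A$ is full.
\end{lemma}
\begin{proof}
Let $E$ consist of those $\delta<\kappa$ such that, for all $A\in\mathcal A$ and all tuples $u$ of length less than $n$ with entries below $\delta$, the set $N(A,u)$ is either unbounded or contained in $\delta$. For each $\xi<\kappa$, fewer than $\kappa$ pairs $(A,u)$ have all entries of $u$ below $\xi$. Since $\kappa$ is regular and uncountable, $E$ contains a club.

Let $(\gamma_1,\dots,\gamma_n)\in A$ be as in the statement; this tuple is good for $A$. Suppose that $(\gamma_1,\dots,\gamma_j)$ is good, put $u=(\gamma_1,\dots,\gamma_{j-1})$, and take the $\delta\in E$ given for $j$. Then $\gamma_j\in N(A,u)\setminus\delta$, so $N(A,u)$ is unbounded and $u$ is good. After $n$ steps, we see that the empty tuple is good.
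\end{proof}

For $D\subseteq\kappa$ and $s,q\in L$, let $A(D,s,q)$ be the set of all $(\gamma_1,\dots,\gamma_5,\beta)\in[\kappa]^6$ such that $\beta\in D$ and
\begin{equation}\label{pattern}
v_\beta(\gamma_1)<[s]<v_\beta(\gamma_5),\qquad v_\beta(\gamma_2),\,v_\beta(\gamma_4)\in[s],\qquad v_\beta(\gamma_3)=q.
\end{equation}

\begin{lemma}\label{fullcell}
If $D\subseteq\kappa$ is unbounded, then $A(D,s,q)$ is full for some $s,q\in L$.
\end{lemma}
\begin{proof}
There are only $\lambda$ sets of the form $A(D,s,q)$, so Lemma \ref{club} provides one set $E$ for all of them. Let $\rho=\lambda\cdot\omega$, and note that $\rho<\kappa$. Take a strictly increasing sequence $\langle\delta_j:j\leq\rho+1\rangle$ in $E$, and some $\beta\in D$ with $\beta\geq\delta_{\rho+1}$. Put $t_j=v_\beta(\delta_j)$ for $j\leq\rho$; this is a strictly increasing sequence in $L$.

\begin{tclaim}
There are $s\in L$ and $0<j<j'<j''<\rho$ such that $t_j,t_{j'},t_{j''}\in[s]$ and $t_0<[s]<t_\rho$.
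\end{tclaim}
\begin{proof}
Let $T$ be the finite set of all initial segments of $t_0$ and of $t_\rho$, including these two sequences and the empty one. For all but finitely many $j<\rho$ we have $t_j\notin T$. For such a $j$, let $u_j$ be the longest initial segment of $t_j$ which is in $T$, and let $i_j<\lambda$ be the next entry of $t_j$. So $u_j\conc i_j\notin T$.

For each $n<\omega$, some $u\in T$ is equal to $u_j$ for $\lambda$ many $j$ in the interval $[\lambda\cdot n,\lambda\cdot(n+1))$. As $T$ is finite, the same $u$ works for two different values of $n$. Hence there are a set $J\subseteq\rho$ of size $\lambda$ and an index $j^*<\rho$ above $J$ such that $u_j=u$ for all $j\in J\cup\{j^*\}$. For $j\in J$, the inequality $t_j<t_{j^*}$ gives $i_j\leq i_{j^*}$. Thus $i_j$ takes fewer than $\lambda$ values on $J$, and some value $i$ is taken at three indices $j<j'<j''$ of $J$.

Let $s=u\conc i$. Then $t_j,t_{j'},t_{j''}\in[s]$. Since $s\notin T$, neither $t_0$ nor $t_\rho$ is in $[s]$. So $j>0$, and $t_0<[s]<t_\rho$ by convexity.
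\end{proof}

Let $q=t_{j'}$. Then $(\delta_0,\delta_j,\delta_{j'},\delta_{j''},\delta_\rho,\beta)\in A(D,s,q)$. The first five coordinates are in $E$, and $\delta_\rho<\delta_{\rho+1}\leq\beta$. By the choice of $E$, the set $A(D,s,q)$ is full.
\end{proof}

Next, we take two classes with the same $s$ and $q$, and interlace their tuples.

\begin{lemma}\label{interlace}
Suppose that $Z\subseteq\kappa$ is unbounded and that $D_\alpha\subseteq\kappa$ is unbounded for each $\alpha\in Z$. Then there is $\alpha\in Z$ such that for unboundedly many $\alpha'\in Z\setminus(\alpha+1)$ there is an unbounded $B\subseteq D_\alpha\setminus(\alpha'+1)$ with the following property:
\begin{enumerate}
\item[$(*)$] for every $\xi<\kappa$ there is $\beta'\in D_{\alpha'}$ above $\xi$ such that $(\beta,\beta')$ crosses at $(\alpha',b)$ whenever $\beta\in B$ and $\beta\leq b\leq\xi$.
\end{enumerate}
\end{lemma}
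\begin{proof}
By Lemma \ref{fullcell} and since $|L\times L|<\kappa$, there are $s,q\in L$ and an unbounded $Z'\subseteq Z$ such that $A_\alpha=A(D_\alpha,s,q)$ is full for all $\alpha\in Z'$. Fix any $\alpha\in Z'$ and a pair $(\gamma_1,\gamma_2)$ which is good for $A_\alpha$. We show that every $\alpha'\in Z'$ above $\alpha$ and $\gamma_2$ is as required.

Extend $(\gamma_1,\gamma_2)$ to a tuple $(\gamma_1,\dots,\gamma_5)$ which is good for $A_\alpha$ and has $\gamma_3>\alpha'$. Then choose $(\gamma'_1,\gamma'_2,\gamma'_3)$ good for $A_{\alpha'}$ with $\gamma'_1>\gamma_5$. The set
$$B=\{\beta>\gamma'_3:(\gamma_1,\dots,\gamma_5,\beta)\in A_\alpha\}$$
is an unbounded subset of $D_\alpha\setminus(\alpha'+1)$. Given $\xi<\kappa$, extend $(\gamma'_1,\gamma'_2,\gamma'_3)$ to an element $(\gamma'_1,\dots,\gamma'_5,\beta')$ of $A_{\alpha'}$ with $\gamma'_4>\xi$.

Now let $\beta\in B$ and $\beta\leq b\leq\xi$. Our ordinals are arranged as follows:
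$$\gamma_2<\alpha'<\gamma_3<\gamma_5<\gamma'_1<\gamma'_3<\beta\leq b<\gamma'_4<\beta'.$$
By \eqref{pattern} and monotonicity,
$$v_\beta(\gamma_2)<v_\beta(\alpha')<v_\beta(\gamma_3)=q=v_{\beta'}(\gamma'_3)<v_{\beta'}(b)<v_{\beta'}(\gamma'_4).$$
The first and last terms are in $P=[s]$, so all the terms are. This proves (C1) and (C2). Finally, $P<v_\beta(\gamma_5)$ and $v_{\beta'}(\gamma'_1)<P$. Hence $v_\beta^{-1}(P)$ lies below $\gamma_5$, while $v_{\beta'}^{-1}(P)$ lies above $\gamma'_1$. As $\gamma_5<\gamma'_1$, we get (C3).
\end{proof}

\begin{theorem}\label{main}
Let $\kappa$ be a successor cardinal. There is a triangle-free graph $G_\kappa$ with a partition of its vertices into $\kappa$ classes of size $\kappa$ so that any set which meets $\kappa$ classes in a set of size $\kappa$ contains an induced copy of the half graph $H_{\kappa,\kappa}$. In particular, $$\kappa^2\narrow(\kappa^2,3)^2.$$
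\end{theorem}
\begin{proof}
Take the graph and the classes from Definition \ref{graph}. The graph is triangle-free by Proposition \ref{trianglefree}. Given $X\subseteq[\kappa]^2$, let
$$D_\alpha=\{\beta:(\alpha,\beta)\in X\}\qquad\text{and}\qquad Z=\{\alpha<\kappa:|D_\alpha|=\kappa\}.$$
Suppose that $|Z|=\kappa$, and let $\alpha<\alpha'$ and $B$ be given by Lemma \ref{interlace}. By recursion on $i<\kappa$, choose $\beta_i\in B$ above all $\beta'_j$ with $j<i$, and then choose $\beta'_i$ by applying $(*)$ to $\xi=\beta_i$. Let $x_i=(\alpha,\beta_i)$ and $y_i=(\alpha',\beta'_i)$; all these vertices are in $X$.

If $i\leq j$, then $\alpha<\alpha'<\beta_i<\beta'_j$, and $(\beta_i,\beta'_j)$ crosses at $(\alpha',\beta_i)$ by $(*)$. So $x_iy_j$ is an edge. If $i>j$, then $\beta'_j<\beta_i$ and $x_iy_j$ is not an edge. There are no edges inside a class, so we have an induced copy of $H_{\kappa,\kappa}$.

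For the last assertion, note that if $Z$ is bounded by some $\zeta<\kappa$, then $\otp(X)\leq\kappa\cdot\zeta+\kappa<\kappa^2$. Hence every set of order type $\kappa^2$ contains an edge.
\end{proof}

\section{Higher powers, singular cardinals and more colours}\label{moresec}

\subsection{Higher powers}
Let $X$ be a set of $m$-tuples from $\kappa$. We say that $S\subseteq\{1,\dots,m\}$ is \emph{free} for $X$ if
$$\mathsf Q_1x_1\dots\mathsf Q_mx_m\ \ (x_1,\dots,x_m)\in X,$$
where $\mathsf Q_j$ is $\unb$ for $j\in S$ and $\exists$ otherwise. Subsets of free sets are free. We include a proof of the following standard fact.

\begin{lemma}\label{free}
Let $m,n<\omega$, and let $X$ be a set of $m$-tuples from $\kappa$. If no set of size $n$ is free for $X$, then $\otp(X)<\kappa^n$.
\end{lemma}
\begin{proof}
If $n=0$, then $X$ is empty. If $m=0$ and $n\geq1$, then $\otp(X)\leq1<\kappa^n$. So let $m,n\geq1$; we use induction on $m$.

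Let $X_\gamma=\{w:\gamma\conc w\in X\}$. No $X_\gamma$ has a free set of size $n$. Also, the $\gamma$ for which $X_\gamma$ has a free set of size $n-1$ are bounded by some $\zeta<\kappa$. Otherwise one such set would work for unboundedly many $\gamma$, and adding the first coordinate would give a free set of size $n$ for $X$. By induction, $\otp(X_\gamma)<\kappa^n$ for all $\gamma$, and $\otp(X_\gamma)<\kappa^{n-1}$ for $\gamma\geq\zeta$.

For every $p<\omega$, a sum of fewer than $\kappa$ ordinals below $\kappa^p$ is below $\kappa^p$, by the regularity of $\kappa$. So the tuples of $X$ with first coordinate less than $\zeta$ have order type less than $\kappa^n$, and the remaining ones have order type at most $\kappa^{n-1}$. Hence $\otp(X)<\kappa^n$.
\end{proof}

\begin{theorem}\label{powers}
If $\kappa$ is a successor cardinal and $1\leq k<\omega$, then $\kappa^{2k}\narrow(\kappa^{k+1},3)^2$.
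\end{theorem}
\begin{proof}
We define a graph on $[\kappa]^{2k}$. Suppose that $x$ precedes $y$ lexicographically. Let $i=i(x,y)$ be the first coordinate where they differ, and let $\ell=2k+1-i$. We join $x$ and $y$ if $i\leq k$,
\begin{equation}\label{blocks}
x_{\ell-1}<y_i,\qquad y_{\ell-1}<x_\ell,\qquad x_{2k}<y_\ell,
\end{equation}
and $(x_\ell,y_\ell)$ crosses at $(y_i,x_{2k})$. Note that $i\leq\ell-1$, so \eqref{blocks} implies $y_i<x_\ell$. For $k=1$ this graph is $G_\kappa$.

\begin{tclaim}
The graph is triangle-free.
\end{tclaim}
\begin{proof}
Suppose that $x,y,z$ form a triangle and are listed in lexicographic order. Let $i=i(x,z)$ and $\ell=2k+1-i$. Then $i=\min\{i(x,y),i(y,z)\}$, so there are three cases.

If $i(x,y)=i(y,z)=i$, then $y_i<z_i<x_{2k}<y_{2k}$ by \eqref{blocks}. This contradicts Lemma \ref{nothree}, applied to these four ordinals and $(\beta_1,\beta_2,\beta_3)=(x_\ell,y_\ell,z_\ell)$.

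If $i(x,y)>i=i(y,z)$, then $\ell'=2k+1-i(x,y)$ is at most $\ell-1$. Applying \eqref{blocks} to the edges $xy$, $yz$ and $xz$ in turn, we reach the contradiction
$$x_{2k}<y_{\ell'}\leq y_{\ell-1}<z_i<x_\ell\leq x_{2k}.$$

If $i(y,z)>i=i(x,y)$, then $\ell'=2k+1-i(y,z)$ is at most $\ell-1$. This time the edges $yz$, $xz$ and $xy$ give the contradiction
\[y_{2k}<z_{\ell'}\leq z_{\ell-1}<x_\ell\leq x_{2k}<y_\ell\leq y_{2k}.\qedhere\]
\end{proof}

\begin{tclaim}
Every $X\subseteq[\kappa]^{2k}$ of order type $\kappa^{k+1}$ contains an edge.
\end{tclaim}
\begin{proof}
By Lemma \ref{free}, $X$ has a free set of size $k+1$. This set contains one of the $k$ pairs $\{i,\ell\}$ with $i\leq k$ and $\ell=2k+1-i$. So $\{i,\ell\}$ is free. That is, there are a tuple $u$ of length $i-1$, an unbounded $Z\subseteq\kappa$, and for each $\alpha\in Z$ a tuple $u_\alpha$ of length $\ell-1$ extending $u\conc\alpha$, such that
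$$D_\alpha=\{\beta:u_\alpha\conc\beta\text{ is an initial segment of an element of }X\}$$
is unbounded.

Apply Lemma \ref{interlace} to get $\alpha$, then some $\alpha'>\max u_\alpha$, and then $B$. Pick $\beta\in B$ above $\max u_{\alpha'}$, and $x\in X$ extending $u_\alpha\conc\beta$. Let $\beta'$ be given by $(*)$ for $\xi=x_{2k}$, and pick $y\in X$ extending $u_{\alpha'}\conc\beta'$. Then $i(x,y)=i$ and \eqref{blocks} holds. Moreover, $(x_\ell,y_\ell)=(\beta,\beta')$ crosses at $(\alpha',x_{2k})=(y_i,x_{2k})$. So $xy$ is an edge.
\end{proof}

The two claims prove the theorem.
\end{proof}

\subsection{Singular cardinals}
Theorem \ref{main} transfers to singular cardinals by the usual method of pulling a graph back along a map.

\begin{cor}\label{singular}
If $\mu$ is an infinite cardinal and $\mu^2\to(\mu^2,3)^2$, then $\cf(\mu)$ is either $\omega$ or weakly inaccessible.
\end{cor}
\begin{proof}
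Suppose that $\kappa=\cf(\mu)$ is a successor cardinal. By Theorem \ref{main}, we may assume that $\kappa<\mu$. Take an increasing sequence $\langle\mu_i:i<\kappa\rangle$ cofinal in $\mu$, and let $\pi(\xi)=\min\{i:\xi<\mu_i\}$ for $\xi<\mu$. Join two points of $\mu\times\mu$ if their images under $\pi\times\pi$ are adjacent vertices of $G_\kappa$. This graph is triangle-free.

Let $X\subseteq\mu\times\mu$ be independent, and put $X_i=\{(\xi,\eta)\in X:\pi(\xi)=i\}$. By Theorem \ref{main}, there is $i_0<\kappa$ such that, for each $i>i_0$, the set $\{\pi(\eta):(\xi,\eta)\in X_i\}$ is bounded in $\kappa$. So $|X_i|<\mu$ for $i>i_0$. As $\cf(\mu)=\kappa$, every proper initial segment of $\bigcup_{i>i_0}X_i$ has size less than $\mu$. Hence $\otp(X)\leq\mu\cdot\mu_{i_0}+\mu<\mu^2$.
\end{proof}

\subsection{More colours}
If $\lambda$ is regular, then there is a map $c:[\kappa]^2\to\kappa$ with the following property: for all unbounded $B,B'\subseteq\kappa$ and all $\tau<\kappa$, there are $\beta\in B$ and $\beta'\in B'$ with $\beta<\beta'$ and $c(\beta,\beta')=\tau$. This is due to J. Moore \cite{moore} for $\kappa=\omg$; for the general statement, see A. Rinot and S. Todorcevic \cite{RT}.

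\begin{cor}
If $\kappa$ is the successor of a regular cardinal, then the edges of the triangle-free graph $G_\kappa$ can be coloured with $\kappa$ colours so that every set of order type $\kappa^2$ contains edges of all colours.
\end{cor}
\begin{proof}
Give the edge $\{(\alpha,\beta),(\alpha',\beta')\}$ with $\beta<\beta'$ the colour $c(\beta,\beta')$. In the half graph from the proof of Theorem \ref{main}, $x_iy_j$ is an edge whenever $\beta_i<\beta'_j$. Apply the property of $c$ to $\{\beta_i:i<\kappa\}$ and $\{\beta'_i:i<\kappa\}$.
\end{proof}

\section{Open problems}\label{probsec}

\subsection{Inaccessible cardinals}
Our proof needs a linear order of size less than $\kappa$ into which every ordinal below $\kappa$ embeds. There is no such order when $\kappa$ is a limit cardinal. By Corollary \ref{singular}, the uncountable regular cardinals for which \eqref{question} remains to be understood are the weakly inaccessible ones.

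\begin{prob}
Suppose that $\kappa$ is uncountable and regular, and that $\kappa^2\to(\kappa^2,3)^2$. Must $\kappa$ be weakly Mahlo? Must it be weakly compact in the constructible universe?
\end{prob}

\subsection{Sparser graphs and other order types}
Lemma \ref{nothree} compares two cells, and we do not see how to control the larger number of cells that appear along a longer cycle.

\begin{prob}
Is there, in ZFC, a graph on $\omg^2$ with no cycles of length $3$ or $5$ and no independent set of order type $\omg^2$?
\end{prob}

Finally, the bound on the independent sets in Theorem \ref{powers} grows with $k$, so these graphs do not immediately combine into one on $\omg^\omega$.

\begin{prob}
Is $\omg^\omega\to(\omg^\omega,3)^2$ consistent?
\end{prob}

\end{document}
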